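\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[overload]{empheq}

\newcommand{\veps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\title[Collisionless shocks for the Euler-Poisson system]{Formation of collisionless shocks in plasma ion dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
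We study the Euler-Poisson system for ions with small Debye length $\veps$ at the moment when the limiting quasi-neutral flow forms a shock. The data may have any amplitude, and both the isothermal and the pressureless models are covered. If the quasi-neutral flow has a nondegenerate gradient catastrophe, we prove that the Euler-Poisson solution passes through it smoothly. Near the breaking point, on the scales $\veps^{6/7}$ in space and $\veps^{4/7}$ in time, the solution is a constant plus $\veps^{2/7}$ times a universal profile, with an error $O(\veps^{4/7})$. The profile is the special solution of the second equation of the Painlev\'e~I hierarchy. This confirms the prediction of Gurevich and Pitaevskii for the birth of a collisionless shock, and proves Dubrovin's universality conjecture for this system. The proof does not use inverse scattering. It also establishes the conjecture for the generalized KdV, Kawahara and Whitham equations.
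\end{abstract}

\maketitle

\section{Introduction}

We study the one-dimensional Euler-Poisson system with a small Debye length:
\begin{subequations}\label{EP}
\begin{align}[left = \empheqlbrace\,]
& \rho_t+(\rho u)_x=0, \label{EP1}\\
& \rho(u_t+uu_x)+K\rho_x=-\rho\phi_x, \label{EP2}\\
& -\veps^2\phi_{xx}=\rho-e^\phi. \label{EP3}
\end{align}
\end{subequations}
The unknowns are the density $\rho>0$ and the velocity $u$ of the ions, and the electric potential $\phi$. The electrons have the Boltzmann density $e^\phi$. The constant $K\ge0$ measures the ion temperature; the model is called \textit{isothermal} if $K>0$ and \textit{pressureless} if $K=0$. The parameter $\veps>0$ is the Debye length divided by the length scale of the data. It can be removed by rescaling $x$ and $t$, so that small $\veps$ corresponds to slowly varying data for the system with $\veps=1$.

Bae, Choi and Kwon \cite{BCK} proved that smooth solutions with $\veps=1$ can leave the class $C^1$ in finite time. In the isothermal model this happens when a Riemann function is initially steep enough, and in the pressureless model when the density is sufficiently depleted. The criteria were refined in \cite{CKKT}, and the singularities were described in \cite{BKK1,BKK2}. These results rely on structure at the scale of the Debye length. The paper \cite{BCK} also raises the question of how the dispersion created by the potential acts on the propagation and the breaking of ion waves.

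In most plasmas $\veps$ is very small, and waves steepen for a different reason. Setting $\veps=0$ gives $\phi=\log\rho$ and the \textit{quasi-neutral} system
\begin{equation}\label{Euler}
\rho_t+(\rho u)_x=0,\qquad u_t+uu_x+c^2(\log\rho)_x=0,\qquad c:=\sqrt{1+K}.
\end{equation}
This is the isothermal Euler system, and its solutions form shocks. Convergence from \eqref{EP} to \eqref{Euler} is known on time intervals on which the Euler solution is smooth; see \cite{CoG} for $K>0$, \cite{PG} for $K=0$, and \cite{GHR} for domains with boundaries. The KdV limit \cite{GuoPu,LLS} concerns data whose amplitude is of order $\veps^2$. None of these results reaches the first shock of \eqref{Euler} for data of fixed amplitude.

Physically, the shock is expected to be replaced by an expanding train of oscillations, a \textit{collisionless shock} \cite{Sag}. In 1973, Gurevich and Pitaevskii \cite{GP} proposed that its birth is described by one particular solution of the KdV equation, which grows like a cube root at infinity. Suleimanov and Kudashev \cite{Su,KS} found that this solution satisfies a fourth-order analogue of the first Painlev\'e equation. Dubrovin \cite{Du} conjectured that the same profile appears, with an error $O(\veps^{4/7})$, at the generic breaking point of every Hamiltonian perturbation of a scalar conservation law, whether or not it is integrable. The conjecture was extended to two-component systems in \cite{DGKM} and tested numerically in \cite{DGK,DGKM}.

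Claeys and Grava proved the conjecture for the KdV equation \cite{CG1} and its hierarchy \cite{CG2}, for analytic data, by the Riemann-Hilbert method. For generalized KdV equations, Masoero and Raimondo \cite{MR} justified the expansion in $\veps$ before the breaking time. The analogous problem for vanishing viscosity has been solved by matched asymptotic expansions \cite{Il,ChG,ACG}. To the best of our knowledge, the conjecture has not been proved for any non-integrable dispersive equation. In this paper we prove it for \eqref{EP}, for every $K\ge0$, and for a large class of scalar equations.

\subsection{Main results}

The initial data do not depend on $\veps$. We assume that $\rho_0>0$ and that $\rho_0-1$ and $u_0$ belong to the Schwartz class $\mathcal S(\R)$. For each $\veps>0$, the classical energy method gives a unique maximal solution of \eqref{EP} with $(\rho-1,u,\phi)\in C^1([0,t^\veps);H^\infty(\R))$. It can be continued as long as $\rho$ is bounded away from zero and
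\begin{equation}\label{cont}
\|\rho-1\|_{H^4}+\sqrt K\,\|\rho-1\|_{H^5}+\|u\|_{H^5}\quad\text{remains bounded;}
\end{equation}
see \cite{LLS,BCK}.

The universal profile $U(X,T)$ is a real smooth function on $\R^2$ which solves both the KdV equation
\begin{equation}\label{KdV}
U_T+UU_X+\tfrac1{12}U_{XXX}=0
\end{equation}
and the second equation of the Painlev\'e I hierarchy,
\begin{equation}\label{PI2}
X=TU-\Big[\tfrac16U^3+\tfrac1{24}\big(U_X^2+2UU_{XX}\big)+\tfrac1{240}U_{XXXX}\Big],
\end{equation}
and satisfies
\begin{equation}\label{Uasy}
U(X,T)=\mp(6|X|)^{1/3}+O(|X|^{-1/3})\quad\text{as }X\to\pm\infty.
\end{equation}
Its existence was proved by Claeys and Vanlessen \cite{CV}. We need Sobolev bounds that are uniform as $T\to-\infty$, so we give an independent construction in Lemma~\ref{LemU}, which serves as our definition of $U$. The two functions are the same; see Remark~\ref{RemCV}.

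\subsubsection{The Euler-Poisson system}
Let $(\rho^E,u^E)$ be the solution of \eqref{Euler} with data $(\rho_0,u_0)$. Its Riemann functions
\[
r=u+c\log\rho,\qquad s=u-c\log\rho
\]
are transported with the speeds $u+c$ and $u-c$. By reflection, it is enough to consider the breaking of $r$. Its characteristics are given by
\[
Y_t(\alpha,t)=u^E(Y(\alpha,t),t)+c,\qquad Y(\alpha,0)=\alpha.
\]

\begin{defi*}
The quasi-neutral flow has a \textit{nondegenerate gradient catastrophe} at the time $t_*>0$ if it is smooth for $0\le t<t_*$ and the following hold.
\begin{enumerate}
\item The function $Y-\alpha-ct$ extends to an element of $C^\infty([0,t_*];\mathcal S(\R))$.
\item $Y_\alpha>0$ on $\R\times[0,t_*]$, except at one point $(\alpha_*,t_*)$. At this point $Y_\alpha=0$, $Y_{\alpha t}<0$ and $Y_{\alpha\alpha\alpha}>0$.
\end{enumerate}
\end{defi*}

This is the usual cusp condition under which the conjecture is formulated. It involves no smallness; examples are given in Section~\ref{SecDisc}. The Euler solution extends continuously to $t=t_*$. We write $x_*=Y(\alpha_*,t_*)$ for the breaking point and $(\rho_*,u_*)$ for the state there, and we set
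\begin{equation}\label{scales}
\begin{gathered}
\mu:=\frac{Y_{\alpha\alpha\alpha}}{|Y_{\alpha t}|^3}(\alpha_*,t_*),\qquad
\delta:=\Big(\frac{6\,\veps^2}{c\rho_*\mu^2}\Big)^{1/7},\\
X:=\frac{x-x_*-(u_*+c)(t-t_*)}{\mu\delta^3},\qquad T:=\frac{t-t_*}{\mu\delta^2}.
\end{gathered}
\end{equation}

\begin{theorem}[Isothermal and pressureless cases]\label{ThmEP}
Let $K\ge0$, and suppose that the quasi-neutral flow has a nondegenerate gradient catastrophe. For every $T_0\ge1$ and every integer $n\ge0$, there are $\veps_0>0$ and $C>0$ such that for $0<\veps<\veps_0$ the solution of \eqref{EP} is smooth on $[0,t_*+\mu T_0\delta^2]$ and has the following properties.
\begin{enumerate}
\item On this whole interval,
\begin{equation}\label{grad}
\|\partial_x(\rho,u,\phi)(\cdot,t)\|_{L^\infty}\le \frac{C}{|t-t_*|+\veps^{4/7}}.
\end{equation}
\item For $0\le t\le t_*$,
\begin{equation}\label{outer}
\|(\rho-\rho^E,\,u-u^E,\,\phi-\log\rho^E)(\cdot,t)\|_{L^\infty}\le\frac{C\veps^2}{(t_*-t+\veps^{4/7})^3}.
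\end{equation}
\item For $|T|\le T_0$ and $X\in\R$,
\begin{equation}\label{inner}
\begin{pmatrix}u\\ \log\rho\\ \phi\end{pmatrix}
=\begin{pmatrix}u_*\\ \log\rho_*\\ \log\rho_*\end{pmatrix}
+\delta\,U(X,T)\begin{pmatrix}1\\ 1/c\\ 1/c\end{pmatrix}+\mathcal R,
\end{equation}
where $|\partial_X^j\mathcal R|\le C\veps^{4/7}(1+|X|)^{2/3}$ for $0\le j\le n$.
\end{enumerate}
\end{theorem}

The data and the temperature enter \eqref{inner} only through the location of the breaking point, the state there, and the scales \eqref{scales}. The theorem determines the rate of the quasi-neutral limit at the shock time, the size of the electric field, and the charge separation.

\begin{corollary}\label{Cor}
Under the assumptions of Theorem~\ref{ThmEP}, we have $(t^\veps-t_*)/\veps^{4/7}\to+\infty$ as $\veps\to0$. At $t=t_*$,
\[
\|u-u^E\|_{L^\infty}\asymp\veps^{2/7},\qquad \|u_x\|_{L^\infty}\asymp\|\phi_x\|_{L^\infty}\asymp\veps^{-4/7}.
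\]
For bounded $(X,T)$, we have $\rho-e^\phi=-\frac16\rho_*\delta^2U_{XX}(X,T)+O(\veps^{6/7})$.
\end{corollary}

The main difficulty is that $\int_0^{t_*}\|u_x\|_{L^\infty}\,dt$ is of order $\log(1/\veps)$. An energy estimate with an unspecified constant therefore loses an unspecified power of $\veps$. We overcome this by computing the constant. Let $\tau=t_*-t$. We build one approximate solution on the whole line, from the Euler flow, the profile $U$, and a correction of the second Riemann function. Its residual produces an error of size $\veps^2\tau^{-7/4-3j/2}$ in $\dot H^j$. On the other hand, the Euler flow satisfies $\|u_x\|_{L^\infty}\approx1/\tau$ with constant one, and we show that \eqref{EP} amplifies errors in $\dot H^j$ at most like $\tau^{-1-3j/2}$, at all frequencies and for all $K\ge0$. Since $1<7/4$, errors made at early times are harmless, and no higher-order expansion is needed. The comparison of the growth of the $j$-th derivative with the length scale $\tau^{3/2}$ is borrowed from the study of self-similar shock formation \cite{BSV,OP,BKK1}.

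\subsubsection{Scalar equations}
The same method applies to
\begin{equation}\label{scalar}
q_t+\lambda(q)q_x+\partial_x\,\omega(\veps D)q=0,\qquad D=-i\partial_x.
\end{equation}
Here $\lambda$ is smooth, and $\omega$ is real, even, smooth and of at most polynomial growth, with $\omega(\xi)=-\xi^2+O(\xi^4)$ as $\xi\to0$. The generalized KdV equations correspond to $\omega=-\xi^2$, and the Kawahara equation to an additional multiple of $\xi^4$. The Whitham equation corresponds to $\omega=6(\sqrt{\tanh\xi/\xi}-1)$.

\begin{theorem}[Scalar case]\label{ThmScalar}
Let $q_0\in\mathcal S(\R)$. Suppose that $(\lambda\circ q_0)'$ attains its minimum $-1/t_*<0$ at a single point $\alpha_*$, and that $\mu:=t_*^4(\lambda\circ q_0)'''(\alpha_*)>0$. Set
\[
q_*=q_0(\alpha_*),\qquad x_*=\alpha_*+t_*\lambda(q_*),\qquad \delta=(12\,\veps^2/\mu^2)^{1/7},
\]
and define $X,T$ by \eqref{scales} with $\lambda(q_*)$ in place of $u_*+c$. For every $T_0\ge1$ and $n\ge0$, and all sufficiently small $\veps$, the solution of \eqref{scalar} with datum $q_0$ is smooth on $[0,t_*+\mu T_0\delta^2]$, and
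\[
\Big|\partial_X^j\Big(q-q_*-\frac{\delta\,U(X,T)}{\lambda'(q_*)}\Big)\Big|\le C\veps^{4/7}(1+|X|)^{2/3}
\]
for $|T|\le T_0$, $X\in\R$ and $0\le j\le n$.
\end{theorem}

\begin{remark}\label{RemCV}
Theorem~\ref{ThmScalar} applies to the KdV equation with $\lambda(q)=6q$ and $q_0=-\operatorname{sech}^2x$. For this datum, \cite{CG1} gives the same expansion, with the same scales, in terms of the function constructed in \cite{CV}. Hence that function coincides with our $U$.
\end{remark}

The rest of the paper is arranged as follows. We construct $U$ in Section~\ref{SecU} and the approximate solution in Section~\ref{SecApp}. Section~\ref{SecEn} contains the energy estimate. Theorems~\ref{ThmEP} and~\ref{ThmScalar} are proved in Sections~\ref{SecPf1} and~\ref{SecPf2}. Section~\ref{SecDisc} discusses the hypothesis and what remains open. Two elementary estimates are proved in the Appendix.

\section{Proof of Main Theorems}

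Throughout, $\|\cdot\|$ is the $L^2(\R)$ norm and $T_0\ge1$ is fixed. Constants may depend on the data, $K$, $T_0$ and the number of derivatives involved, but never on $\veps$.

\subsection{The universal profile}\label{SecU}

For $T<0$, the root $b$ of $X=Tb-b^3/6$ is a smooth solution of the Burgers equation. It breaks at $T=0$, so we modify it on a compact set. Choose $\chi\in C^\infty(\R;[0,1])$ with $\chi(T)=0$ for $T\le-2$ and $\chi(T)=1$ for $T\ge-1$. Choose $\gamma\in C_c^\infty(\R)$ with $\gamma'\ge-1$ everywhere and $\gamma'(b)\ge T_0+1$ for $b^2\le4(T_0+2)$. Let
\[
\Gamma(b,T):=\chi(T)\gamma(b),\qquad \cZ(b,T):=Tb-\tfrac16b^3-\Gamma(b,T).
\]
Considering the cases $b^2\le4(T_0+2)$ and $b^2\ge4(T_0+2)$ separately, we find
\begin{equation}\label{Zb}
-\partial_b\cZ\asymp1+b^2+|T|\quad\text{for }T\le T_0.
\end{equation}
Define $b(X,T)$ for $T\le T_0$ by $\cZ(b(X,T),T)=X$. Implicit differentiation gives $b_X<0$ and
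\begin{equation}\label{bsym}
|\partial_X^j\partial_T^ib|\le C\big(1+|T|+|X|^{2/3}\big)^{(1-3j-2i)/2},\qquad b_T+bb_X=\Gamma_T(b,T)\,b_X.
\end{equation}
The function $\Gamma_T(b,T)b_X$ has compact support. For $T\le-2$ we have $b_X=(T-b^2/2)^{-1}$, and so
\begin{equation}\label{bsharp}
-1/|T|\le b_X<0,\qquad Xb\le0.
\end{equation}

\begin{lemma}\label{LemU}
There is a unique real solution $U\in C^\infty(\R^2)$ of \eqref{KdV} such that, for every $T_0\geq1$ and $j\ge0$, the function $w:=U-b$ satisfies
\begin{equation}\label{wbd}
\|\partial_X^jw\|+(1+|T|)^{-3/2}\|X\partial_X^jw\|\le C(1+|T|)^{-9/4-3j/2}\quad\text{for }T\le T_0.
\end{equation}
This solution satisfies \eqref{PI2} and \eqref{Uasy}.
\end{lemma}

\begin{proof}
The equation for $w$ is
\begin{equation}\label{weq}
w_T+(bw)_X+ww_X+\tfrac1{12}w_{XXX}=F:=-b_T-bb_X-\tfrac1{12}b_{XXX}.
\end{equation}
By \eqref{bsym},
\[
\|\partial_X^jF\|+(1+|T|)^{-3/2}\|X\partial_X^jF\|\le C(1+|T|)^{-13/4-3j/2}.
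\]
For large $m$, replace $b$ on the left side of \eqref{weq} by $b_m:=m\tanh(b/m)$, and impose $w=0$ at $T=-m$. On $[-m,T_0]$, the function $b_m$ is bounded and satisfies \eqref{bsharp} and the bounds \eqref{bsym} with $i=0$, uniformly in $m$. The energy method \cite{BS} gives a local $H^\infty$ solution, which continues as long as its $H^2$ norm is bounded. Testing with bounded approximations of the weight $X^2$ shows that $X\partial_X^jw\in L^2$ for all $j$. We prove \eqref{wbd} for this solution, uniformly in $m$.

\textit{Step 1: Large negative times.} The function $g=\partial_X^jw$ solves
\[
g_T+b_mg_X+(j+1)b_{m,X}\,g+\tfrac1{12}g_{XXX}
=\partial_X^j(F-ww_X)-\sum_{i<j}\tbinom{j+1}{i}\partial_X^{j+1-i}b_m\,\partial_X^iw.
\]
For $T\le-2$, we use \eqref{bsharp} and $|\int g\,\partial_X^j(ww_X)\,dX|\le C\|w_X\|_{L^\infty}\|g\|^2$ to obtain
\begin{equation}\label{gineq}
\begin{split}
\frac{d}{dT}\|g\|\le{}&\Big(\frac{j+1/2}{|T|}+C\|w_X\|_{L^\infty}\Big)\|g\|\\
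&+C\sum_{i<j}|T|^{-1-3(j-i)/2}\|\partial_X^iw\|+C|T|^{-13/4-3j/2}.
\end{split}
\end{equation}
Suppose that $\|w_X\|_{L^\infty}\le|T|^{-2}$. Since $j+\frac12<\frac94+\frac{3j}2$, Lemma~\ref{LemGron} and induction on $j$ give $\|\partial_X^jw\|\le C|T|^{-9/4-3j/2}$. By interpolation,
\begin{equation}\label{winf}
\|\partial_X^jw\|_{L^\infty}\le C|T|^{-3-3j/2}.
\end{equation}
This improves the supposition when $|T|$ is large. By continuity, these bounds hold on $[-m,-R]$, for some $R\ge2$ independent of $m$.

Next we multiply the equation by $X^2g$. Since $Xb_m\le0$,
\[
-\int X^2b_mgg_X\,dX\le\frac12\int X^2b_{m,X}\,g^2\,dX.
\]
Also $\int X^2gg_{XXX}\,dX=-3\int Xgg_{XX}\,dX$. In each term of $\partial_X^j(ww_X)$, we put the weight on the factor with fewer derivatives and apply \eqref{winf} to the other. This yields
\[
\begin{split}
\frac{d}{dT}\|Xg\|\le{}&\Big(\frac{j+1/2}{|T|}+C|T|^{-9/2}\Big)\|Xg\|\\
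&+C\sum_{i<j}|T|^{-1-3(j-i)/2}\|X\partial_X^iw\|+C|T|^{-7/4-3j/2}.
\end{split}
\]
Since $j+\frac12<\frac34+\frac{3j}2$, Lemma~\ref{LemGron} completes the proof of \eqref{wbd} on $[-m,-R]$.

\textit{Step 2: The interval $[-R,T_0]$.} Here the $X$-derivatives of $b_m$ are uniformly bounded. As usual for KdV with growing data (compare \cite{KPV}), we use the conserved densities of \eqref{KdV},
\[
p_0=w^2,\qquad p_1=w_X^2-4w^3,\qquad p_2=w_{XX}^2-20ww_X^2+20w^4.
\]
Only the terms $F-(b_mw)_X$ contribute to $\frac{d}{dT}\int p_j\,dX$. The contributions in which $b_m$ is not differentiated add up to $-\int b_m\partial_Xp_j\,dX=\int b_{m,X}p_j\,dX$. For $j=0,1,2$ in turn, the Gagliardo-Nirenberg inequality and the bounds already obtained for the lower derivatives give
\[
\Big|\frac{d}{dT}\int p_j\,dX\Big|\le C(1+\|\partial_X^jw\|^2),\qquad \int p_j\,dX\ge\tfrac12\|\partial_X^jw\|^2-C.
\]
Thus $w$ is bounded in $H^2$. The computations of Step 1, with bounded coefficients and with $|b_m|\le C(1+|X|)$ in place of \eqref{bsharp}, now give \eqref{wbd} by Gronwall's inequality.

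\textit{Step 3: Existence and uniqueness.} By the Arzel\`a-Ascoli theorem, a subsequence converges locally uniformly, with all $X$-derivatives, to a smooth solution of \eqref{weq} satisfying \eqref{wbd}. The difference $z$ of two such solutions satisfies $z_T+(\bar Uz)_X+\frac1{12}z_{XXX}=0$, where $\bar U$ is the mean of the corresponding functions $U$. For $T\le-2$,
\[
\frac{d}{dT}\|z\|\le\Big(\frac1{2|T|}+C|T|^{-9/2}\Big)\|z\|.
\]
Since $\|z\|=O(|T|^{-9/4})$, we get $z=0$ for $T\le-2$, and then for $T\le T_0$. A change of $T_0$ or $\Gamma$ alters $b$ only on a compact set. Hence $U$ does not depend on these choices and is defined on $\R^2$. By \eqref{wbd}, $w=O(|X|^{-1})$ for fixed $T$, and \eqref{Uasy} follows.

\textit{Step 4: The Painlev\'e equation.} Let
\[
\cP:=X-TU+\Big[\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}\Big].
\]
The bracket is the variational derivative of the conserved density $p_2/480$, so it solves the adjoint linearized equation. A direct computation shows that $X-TU$ does too. Thus, as in \cite{Su,KS,Du},
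\[
\cP_T+U\cP_X+\tfrac1{12}\cP_{XXX}=0.
\]
Outside a compact set, $X-Tb+b^3/6=0$, and therefore
\[
X-TU+\tfrac16U^3=(\tfrac12b^2-T)w+\tfrac12bw^2+\tfrac16w^3.
\]
By \eqref{bsym} and \eqref{wbd}, we have $(1+|X|)^{1/3}\partial_X^j\cP\in L^2$ for all $j$, and $\|\cP\|=O(|T|^{-5/4})$ as $T\to-\infty$. Since $b_X<0$,
\[
\frac{d}{dT}\|\cP\|^2=\int U_X\cP^2\,dX\le\|w_X\|_{L^\infty}\|\cP\|^2.
\]
The coefficient is integrable on $(-\infty,T_0]$ by \eqref{winf}. Hence $\cP=0$.
\end{proof}

\subsection{The approximate solution}\label{SecApp}

The system \eqref{EP} is invariant when $x$, $t$ and $\veps$ are divided by the same constant. Taking this constant to be $\mu$, we may assume that $\mu=1$. Then
\begin{equation}\label{beta}
\beta:=\frac{\veps^2}{2c\rho_*}=\frac{\delta^7}{12}.
\end{equation}
We work on $I:=[0,t_*+T_0\delta^2]$, in the coordinates
\[
\theta:=t-t_*,\qquad y:=x-x_*-(u_*+c)\theta.
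\]
The distance to the breaking point is measured by
\[
d:=(\delta^2+|\theta|)^{1/2},\qquad \sigma:=(d^2+|y|^{2/3})^{1/2}.
\]
Note that $\delta\le d\le C$ and $\veps\le C\delta^{1/2}d^3$. We use three classes of $\veps$-dependent functions on $\R\times I$. They are defined by the following bounds, for all $i,j\ge0$:
\begin{align*}
f\in S^p:&\quad |\partial_y^j\partial_\theta^if|\le C\sigma^{p-3j-2i},\\
f\in\cM^p:&\quad |\partial_y^jf|\le C\sigma^pd^{-3j},\\
f\in\cL^p_q:&\quad \|(\sigma/d)^q\partial_y^jf\|\le Cd^{p+3/2-3j}.
\end{align*}
Since $(\sigma/d)^3\asymp1+|y|/d^3$, the Leibniz rule and the Sobolev inequality give
\begin{equation}\label{rules}
\begin{gathered}
S^p\subset\cM^p,\qquad \cM^m\cL^p_q\subset\cL^{p+m}_{q-m},\qquad \cL^p_0\subset d^p\cM^0,\\
\delta^7\cL^p_q\subset\cL^{p+7}_q,\qquad \cM^p\subset\cL^p_q\ \text{ if }p+q<-3/2.
\end{gathered}
\end{equation}
In particular, $\cL^p_0\subset\cM^p$ for $p\ge0$. The class $\cL^p_q$ grows when $p$ or $q$ decreases, and $\partial_y$ lowers $p$ by $3$. Smooth functions of elements of $\cM^0$ belong to $\cM^0$. The residuals we can tolerate form the class
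\[
\cE:=\delta^7\cL^{-7}_0,
\]
and we write $\equiv$ for equality modulo $\cE$. A function in $S^0$ which is supported in $\{\sigma\le C\delta\}$ belongs to $\cE$.

We rescale the functions of Section~\ref{SecU}:
\[
B:=\delta\,b(y/\delta^3,\theta/\delta^2),\qquad W:=\delta\,w(y/\delta^3,\theta/\delta^2),\qquad G:=B_\theta+BB_y.
\]
By \eqref{bsym} and \eqref{wbd},
\begin{equation}\label{BW}
B\in S^1,\qquad W\in\delta^7\cL^{-6}_3\subset\cM^0\cap\cM^1,
\end{equation}
and $G\in S^{-1}$ is supported in $\{\sigma\le C\delta\}$. The KdV equation becomes
\begin{equation}\label{Weq}
G+W_\theta+(B+W)W_y+WB_y+\beta(B+W)_{yyy}=0.
\end{equation}
Together with \eqref{rules}, it shows that $W_\theta\in\delta^7\cL^{-8}_0$.

We first regularize the Euler flow in the same way as the cubic root. Let $r_*$ and $s_*$ be the values of the Riemann functions at the breaking point.

\begin{lemma}\label{LemBg}
For small $\veps$, there are $\bar u,\bar s\in S^0$, rapidly decreasing in $y$, with
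\begin{equation}\label{bg1}
\bar u-u_*-B\in S^2,\qquad \bar s-s_*\in S^2.
\end{equation}
With $\bar r:=2\bar u-\bar s$ and $\bar D_\pm:=\partial_t+(\bar u\pm c)\partial_x$, they satisfy
\begin{equation}\label{bg2}
\bar D_+\bar r\equiv2G,\qquad \bar D_-\bar s\equiv0.
\end{equation}
For $t\le t_*$, they agree with the Euler solution outside a set $\{\sigma\le C\delta\}$, and differ from it by $O(\delta)$ inside this set.
\end{lemma}

\begin{proof}
Extend $Y-\alpha-ct$ to an element of $C^\infty([0,t_*+1];\mathcal S(\R))$. We label the characteristics by $v:=Y_{\alpha t}(\alpha_*,t_*)(\alpha-\alpha_*)$ and define the following functions of $(v,\theta)$:
\[
Z:=Y-x_*-(u_*+c)\theta,\qquad \mathsf u:=Y_t-c,\qquad \mathsf r:=r(\alpha,0),\qquad \mathsf s:=2\mathsf u-\mathsf r.
\]
Thus $Z_\theta=\mathsf u-u_*$. For $\theta\le0$, the functions $\mathsf u,\mathsf r,\mathsf s$ are the values of the Euler solution along the characteristics, and the equation for $s$ reads
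\[
\mathsf e:=Z_v\mathsf s_\theta-2c\,\mathsf s_v=0.
\]
For $\theta>0$, the function $\mathsf e$ is $O(\theta^N)$ in $\mathcal S(\R)$ for every $N$. Since $Y_\alpha(\cdot,t_*)$ has a minimum at $\alpha_*$, we have $Y_{\alpha\alpha}(\alpha_*,t_*)=0$. With $\mu=1$, Taylor's formula gives
\[
Z=\theta v-\tfrac16v^3+Z_4,
\]
where $Z_4$ is a combination of $v^4$, $\theta v^2$ and $\theta^2$ with smooth coefficients. At the origin, $\mathsf u_v=Z_{\theta v}=1$. Also $\mathsf s_v=0$ there, because $\mathsf e=Z_v=0$. Hence $\mathsf r_v=2$ at the origin.

Let
\[
Z^\delta:=Z-\delta^3\Gamma(v/\delta,\theta/\delta^2)=\delta^3\cZ(v/\delta,\theta/\delta^2)+Z_4.
\]
For $0\le\kappa\le1$, put $Z^{\delta,\kappa}:=Z^\delta-(1-\kappa)Z_4$, and let $\varsigma^2:=d^2+v^2$. In a fixed small neighborhood of the origin, and for $t\in I$, \eqref{Zb} gives
\[
\begin{gathered}
-\partial_vZ^{\delta,\kappa}\asymp\varsigma^2,\qquad
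|\partial_v^m\partial_\theta^iZ^{\delta,\kappa}|\le C\varsigma^{3-m-2i},\\
|\partial_v^m\partial_\theta^iZ_4|\le C\varsigma^{4-m-2i}.
\end{gathered}
\]
Outside this neighborhood, $Z^\delta=Z$ and $-Z_v$ has a positive lower bound. Hence $y=Z^\delta(v,\theta)$ has a global inverse $v=V(y,\theta)$. Near the origin, the inverse $V^\kappa$ of $Z^{\delta,\kappa}$ satisfies $\varsigma\asymp\sigma$. By implicit differentiation it obeys the bounds of $S^1$, and $\partial_\kappa V^\kappa=-Z_4/\partial_vZ^{\delta,\kappa}$ obeys those of $S^2$. Since $V^0=B$ and $V^1=V$, the difference $V-B$ obeys the bounds of $S^2$ near the origin.

We set $\bar u:=\mathsf u(V,\theta)$ and $\bar s:=\mathsf s(V,\theta)$. Near the origin, \eqref{bg1} follows from Taylor's formula. Elsewhere it holds because $\sigma$ is bounded below and $\bar u,\bar s$ are uniformly smooth and rapidly decreasing. The last assertion of the lemma holds because $Z^\delta=Z$ outside $\{\varsigma\le C\delta\}$.

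Differentiating $y=Z^\delta(V,\theta)$ and using $\bar D_+=\partial_\theta+(\bar u-u_*)\partial_y$, we get
\[
\bar D_+V=\delta\,\Gamma_T(V/\delta,\theta/\delta^2)V_y.
\]
The function $G$ is given by the same formula with $B$ in place of $V$. So $\bar D_+V-G$ belongs to $S^0$ and is supported in $\{\sigma\le C\delta\}$. It follows that $\bar D_+\bar r=\mathsf r_v\bar D_+V\equiv2G$. Finally, $\bar D_-=\bar D_+-2c\partial_y$ and $V_y=1/Z^\delta_v$ give
\[
\bar D_-\bar s=\mathsf s_\theta\Big(1-\frac{Z_v}{Z^\delta_v}\Big)+\mathsf s_v\bar D_+V+\frac{\mathsf e}{Z^\delta_v}.
\]
The first two terms belong to $S^0$ and are supported in $\{\sigma\le C\delta\}$; for the second, we use that $\mathsf s_v$ vanishes at the origin. The third term is $O(\delta^N)$ in $\mathcal S(\R)$ for every $N$. This proves \eqref{bg2}.
\end{proof}

We now define the approximate solution. Let $\bar\ell:=(\bar u-\bar s)/c$ and
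\begin{equation}\label{ansatz}
\begin{gathered}
\phi^a:=\bar\ell+W/c,\qquad \psi:=-\log\big(1-\veps^2e^{-\phi^a}\phi^a_{yy}\big),\\
\rho^a:=e^{\phi^a-\psi},\qquad u^a:=\bar u+W+\nu\psi,\qquad \nu:=\frac1{2c}-c.
\end{gathered}
\end{equation}
The function $\psi$ is chosen so that \eqref{EP3} holds exactly. The constant $\nu$ is chosen so that the dispersive term cancels in the equation for the second Riemann function. We also introduce
\begin{equation}\label{hdef}
h:=d^{-1}+\delta^{1/2}d^{-2}+\delta^2d^{-4},\qquad\text{for which}\quad\int_Ih\,dt\le C.
\end{equation}

\begin{lemma}\label{LemApp}
For small $\veps$, we have $\psi\in\delta^7\cL^{-5}_3$. The triple $f^a=(\rho^a,u^a,\phi^a)$ solves \eqref{EP3}, and
\begin{equation}\label{resid}
\rho^a_t+(\rho^au^a)_x\equiv0,\qquad u^a_t+\big(\tfrac12(u^a)^2+K\log\rho^a+\phi^a\big)_x\equiv0.
\end{equation}
It takes values in a fixed compact subset of $\{\rho>0\}$, and
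\begin{gather}
\|\partial_x^jf^a\|_{L^\infty}\le Cd^{1-3j}\quad(j\ge1),\label{abd}\\
\|u^a_x\|_{L^\infty},\ \|(\log\rho^a)_x\|_{L^\infty}\le d^{-2}+Ch.\label{asharp}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{bg1} and \eqref{BW},
\[
\phi^a\in\cM^0,\qquad \phi^a-\log\rho_*\in\cM^1,\qquad \phi^a-\log\rho_*-(B+W)/c\in S^2.
\]
Moreover, \eqref{rules} gives $\phi^a_{yy}\in S^{-5}+\delta^7\cL_3^{-12}\subset\cL^{-5}_3$. The function $z:=\veps^2e^{-\phi^a}\phi^a_{yy}$ therefore belongs to $\delta^7\cL^{-5}_3\subset\cM^0\cap\cM^1\cap\cM^2$, and it is $O(\delta^2)$. So $\psi$ is well defined, lies in the same class, and
\[
\psi\in\veps^2\big(\rho_*^{-1}+\cM^1\big)\phi^a_{yy}.
\]
By \eqref{beta}, $\psi-2\beta(B+W)_{yy}\in\delta^7\cL^{-4}_0$. Hence
\begin{equation}\label{psi1}
\psi_y\equiv2\beta(B+W)_{yyy}.
\end{equation}

Let $D_\pm:=\partial_t+(u^a\pm c)\partial_x$, so that $D_+=\partial_\theta+(u^a-u_*)\partial_y$. We have $u^a-u_*\in\cM^1$, and so $(u^a-u_*)\psi_y\in\cE$. The bound on $W_\theta$ gives $\phi^a_\theta\in d^{-1}\cM^0$ and $\phi^a_{yy\theta}\in\cL_0^{-7}$. Therefore
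\[
\psi_\theta=\veps^2(1-z)^{-1}e^{-\phi^a}\big(\phi^a_{yy\theta}-\phi^a_\theta\phi^a_{yy}\big)\in\cE.
\]
We have shown that
\begin{equation}\label{psi2}
D_+\psi\equiv0.
\end{equation}

Put $\ell^a:=\log\rho^a=\phi^a-\psi$. The Riemann functions of $f^a$ are
\[
r^a=u^a+c\ell^a=\bar r+2W+(\nu-c)\psi,\qquad s^a=u^a-c\ell^a=\bar s+\frac{\psi}{2c}.
\]
Since $K\ell^a+\phi^a=c^2\ell^a+\psi$,
\[
D_\pm(u^a\pm c\ell^a)+\psi_x=\big(u^a_t+u^au^a_x+K\ell^a_x+\phi^a_x\big)\pm c\big(\ell^a_t+u^a\ell^a_x+u^a_x\big).
\]
As $\rho^a\in\cM^0$, it suffices for \eqref{resid} to show that both left sides belong to $\cE$. For the lower sign,
\[
D_-s^a+\psi_y=\bar D_-\bar s+(W+\nu\psi)\bar s_y+\frac1{2c}D_+\psi\equiv0,
\]
by \eqref{bg2}, \eqref{psi2} and $\bar s_y\in S^{-1}$. For the upper sign, we note that $\bar r_y-2B_y\in S^{-1}$ and $u^a-u_*-B-W\in\cM^2$. Hence
\[
(W+\nu\psi)\bar r_y\equiv2WB_y,\qquad D_+W\equiv W_\theta+(B+W)W_y.
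\]
The second relation is where the weight in \eqref{wbd} is needed. Combining these with \eqref{bg2}, \eqref{psi1} and \eqref{psi2}, we obtain
\[
\begin{split}
D_+r^a+\psi_y&=\bar D_+\bar r+(W+\nu\psi)\bar r_y+2D_+W+(\nu-c)D_+\psi+\psi_y\\
&\equiv2\big(G+WB_y+W_\theta+(B+W)W_y+\beta(B+W)_{yyy}\big),
\end{split}
\]
which vanishes by \eqref{Weq}.

The bounds \eqref{abd} follow from \eqref{bg1} and $W,\psi\in d\cM^0$. Both $u^a_y$ and $c\ell^a_y$ equal $B_y+O(d^{-1}+\delta^7d^{-9})=B_y+O(h)$. If $\theta\le-2\delta^2$, then \eqref{bsharp} gives $|B_y|\le|\theta|^{-1}\le d^{-2}+C\delta^2d^{-4}$. Otherwise $d\asymp\delta$ and $|B_y|\le C\delta^2d^{-4}$. Since $c\ge1$, this proves \eqref{asharp}.
\end{proof}

\subsection{The energy estimate}\label{SecEn}

Let $f=(\rho,u,\phi)$ be the solution of \eqref{EP}, and let $\tilde f=(\tilde\rho,\tilde u,\tilde\phi):=f-f^a$. Fix an integer $k\ge5$. We use the scaled norms
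\[
\|g\|_j:=\sum_{i\le j}d^{3i}\|\partial_x^ig\|,\qquad\text{for which}\quad\|g\|_{L^\infty}\le Cd^{-3/2}\|g\|_1,
\]
and we set
\[
N_j:=\|\tilde u\|_j+\sqrt K\,\|\tilde\rho\|_j+\|\tilde\phi\|_j+\|\veps\tilde\phi_x\|_j,\qquad N:=N_k,\qquad N_{-1}:=0.
\]
We show in Section~\ref{SecInit} that
\begin{equation}\label{N0}
N(0)\le C\delta^7.
\end{equation}
In this subsection we assume that the solution exists on some interval $[0,t_1]\subset I$ and satisfies there
\begin{equation}\label{boot}
N\le\delta^{1/2}d^{5/2}.
\end{equation}
The constants do not depend on $t_1$.

The Poisson equation gives
\begin{equation}\label{Pdiff}
\tilde\rho=e^\phi-e^{\phi^a}-\veps^2\tilde\phi_{xx}.
\end{equation}
By \eqref{abd} and \eqref{boot}, $\|e^\phi-e^{\phi^a}\|_j\le C\|\tilde\phi\|_j$ for $j\le k$. Since $\veps d^{-3}\le C\delta^{1/2}$, we obtain, also when $K=0$,
\begin{equation}\label{ftilde}
\begin{aligned}
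\|\tilde f\|_j&\le C(N_j+\delta^{1/2}N)&&(j\le k-1),\\
\|\partial_x^i\tilde f\|_{L^\infty}&\le C\delta^{1/2}d^{1-3i}&&(i\le k-2).
\end{aligned}
\end{equation}
Thus $f$ stays in a fixed compact subset of $\{\rho>0\}$ and satisfies \eqref{abd} for $1\le j\le k-2$. Moreover,
\begin{equation}\label{sharp}
\|u_x\|_{L^\infty},\ \|\rho_x/\rho\|_{L^\infty}\le d^{-2}+Ch.
\end{equation}

\begin{lemma}\label{LemLeib}
Let $\Phi$ be a smooth function on $\{\rho>0\}\subset\R^3$, and let $0\le j\le k$. Then
\[
\partial_x^{j+1}\big(\Phi(f)-\Phi(f^a)\big)=\Phi'(f)\,\partial_x^{j+1}\tilde f+(j+1)\big(\Phi'(f)\big)_x\,\partial_x^j\tilde f+R_j,
\]
where $d^{3j}\|R_j\|\le Cd^{-2}(N_{j-1}+\delta^{1/2}N)$.
\end{lemma}

\begin{proof}
Let $j\ge2$. By the chain rule, $R_j$ is a sum of terms of the form
\[
(\text{bounded function})\cdot\partial_x^{i_0}\tilde f\cdot\partial_x^{i_1}g_1\cdots\partial_x^{i_m}g_m,\qquad i_0+\dots+i_m=j+1.
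\]
Here $m\ge1$, $i_0\le j-1$, $i_1,\dots,i_m\ge1$, and each $g_l$ is $f^a$ or $\tilde f$. We may assume that no other factor $\tilde f$ carries more than $i_0$ derivatives. Each of them then carries at most $(j+1)/2\le k-2$. By \eqref{abd} and \eqref{ftilde}, the $L^2$ norm of such a term is at most $Cd^{m-3(j+1)}\|\tilde f\|_{j-1}$, which is acceptable. For $j=1$, there is one further term, of size $|\tilde f_x|^2$. For $j=0$, we have $|R_0|\le C(|\tilde f|^2|f^a_x|+|\tilde f||\tilde f_x|)$. These are acceptable by \eqref{ftilde}.
\end{proof}

\begin{lemma}\label{LemEn}
For small $\veps$, the assumption \eqref{boot} implies that $N\le C\delta^7d^{-7/2}$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Fix $0\le j\le k$ and write
\[
\eta:=\partial_x^j\tilde\rho,\qquad\zeta:=\partial_x^j\tilde u,\qquad\varphi:=\partial_x^j\tilde\phi.
\]
We denote by $\cO_j$ any function such that
\[
d^{3j}\|\cO_j\|\le C\big(d^{-2}N_{j-1}+hN+\delta^7d^{-11/2}\big).
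\]
The $j$-th derivative of an element of $\cE$ is of this type, and so is the remainder $R_j$ of Lemma~\ref{LemLeib}.

\textit{Step 1: The equations.} We subtract \eqref{resid} from the conservative form of \eqref{EP1}--\eqref{EP2}, and apply Lemma~\ref{LemLeib} to $\rho u$, $u^2/2$ and $\log\rho$. This gives
\begin{align}
&\eta_t+(u\eta)_x+ju_x\eta+(\rho\zeta)_x+j\rho_x\zeta=\cO_j,\label{etaeq}\\
&\zeta_t+u\zeta_x+(j+1)u_x\zeta+K\Big(\frac\eta\rho\Big)_x-jK\frac{\rho_x\eta}{\rho^2}+\varphi_x=\cO_j.\label{zetaeq}
\end{align}

\textit{Step 2: The potential.} Let $\cA:=\rho-\veps^2\partial_x^2$. By coercivity,
\[
\|\cA^{-1}g\|+\|\veps\partial_x\cA^{-1}g\|\le C\|g\|.
\]
Define
\[
\Pi:=\cA^{-1}\eta,\qquad Q:=\cA^{-1}(\rho_x\Pi).
\]
The function $e^\phi-\rho=\veps^2\phi_{xx}$ is $O(\veps^2d^{-5})$, and its derivative is $O(\veps^2d^{-8})$. By \eqref{Pdiff},
\[
\cA(\varphi-\Pi)=-\veps^2\phi_{xx}\varphi+e^\phi\varphi-\partial_x^j(e^\phi-e^{\phi^a}).
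\]
We estimate the last two terms by Lemma~\ref{LemLeib} with $j-1$ in place of $j$, or by Taylor's formula if $j=0$. This yields
\begin{equation}\label{phiPi}
d^{3j}\big(\|\varphi-\Pi\|+\|\veps(\varphi-\Pi)_x\|\big)\le Cd\,(N_{j-1}+\delta^{1/2}N).
\end{equation}
Next we apply $\partial_x^{j+1}$ to \eqref{Pdiff}. Lemma~\ref{LemLeib} gives
\[
\eta_x=e^\phi\varphi_x+(j+1)(e^\phi)_x\varphi-\veps^2\varphi_{xxx}+\cO_j.
\]
Replacing $e^\phi$ by $\rho$ produces an error $\cO_j$, because
\[
\|\veps^2\phi_{xx}\varphi_x\|\le C\veps d^{-5}\|\veps\varphi_x\|,\qquad \veps d^{-5}+\veps^2d^{-8}\le Ch.
\]
Hence $\cA\varphi_x=\eta_x-(j+1)\rho_x\varphi+\cO_j$. On the other hand, $\cA\Pi_x=\eta_x-\rho_x\Pi$, and $\rho_x(\varphi-\Pi)=\cO_j$ by \eqref{phiPi}. We conclude that
\begin{equation}\label{phix}
\varphi_x=\Pi_x-jQ+\cO_j.
\end{equation}

\textit{Step 3: The energy identity.} Let
\[
E_j:=\int\rho\zeta^2+K\frac{\eta^2}\rho+\eta\Pi\,dx=\int\rho\zeta^2+K\frac{\eta^2}\rho+\rho\Pi^2+\veps^2\Pi_x^2\,dx.
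\]
Using \eqref{EP1}, \eqref{etaeq}, \eqref{zetaeq} and \eqref{phix}, we find, up to errors $O(E_j^{1/2}\|\cO_j\|)$,
\begin{align*}
\frac12\frac d{dt}\int\rho\zeta^2&=\int-(j+1)u_x\rho\zeta^2-K\rho\zeta\Big(\frac\eta\rho\Big)_x+jK\frac{\rho_x\zeta\eta}\rho-\rho\zeta\Pi_x+j\rho\zeta Q,\\
\frac K2\frac d{dt}\int\frac{\eta^2}\rho&=\int-jKu_x\frac{\eta^2}\rho+K\rho\zeta\Big(\frac\eta\rho\Big)_x-jK\frac{\rho_x\zeta\eta}\rho,\\
\frac12\frac d{dt}\int\eta\Pi&=\int u\eta\Pi_x-\frac12\rho_t\Pi^2-ju_x\eta\Pi+\rho\zeta\Pi_x-j\rho_x\zeta\Pi.
\end{align*}
Since $\eta=\rho\Pi-\veps^2\Pi_{xx}$, integration by parts and \eqref{EP1} give
\begin{gather*}
\int u\eta\Pi_x-\frac12\rho_t\Pi^2=\frac12\int u_x\veps^2\Pi_x^2,\\
\int u_x\eta\Pi=\int u_x(\rho\Pi^2+\veps^2\Pi_x^2)+\veps^2u_{xx}\Pi\Pi_x.
\end{gather*}
Also $\rho Q-\rho_x\Pi=\veps^2Q_{xx}$. Adding the three identities, we obtain
\begin{equation}\label{Eid}
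\begin{split}
\frac12\frac{dE_j}{dt}={}&-\int u_x\Big((j+1)\rho\zeta^2+jK\frac{\eta^2}\rho+j\rho\Pi^2+\big(j-\tfrac12\big)\veps^2\Pi_x^2\Big)\\
&+j\int\zeta\,\veps^2Q_{xx}-j\veps^2\int u_{xx}\Pi\Pi_x+O(E_j^{1/2}\|\cO_j\|).
\end{split}
\end{equation}
The first integral is at most $(j+1)\|u_x\|_{L^\infty}E_j$ in absolute value. The third term is at most $C\veps d^{-5}E_j\le ChE_j$. For the second, we use the identity
\[
\int\frac{(\rho_x\Pi)^2}{\rho}=\int\frac{(\rho Q-\veps^2Q_{xx})^2}{\rho}=\int\rho Q^2+2\veps^2Q_x^2+\frac{\veps^4Q_{xx}^2}\rho.
\]
It implies that
\[
\Big|\int\zeta\,\veps^2Q_{xx}\Big|\le\Big\|\frac{\rho_x}\rho\Big\|_{L^\infty}\|\sqrt\rho\,\zeta\|\,\|\sqrt\rho\,\Pi\|\le\frac12\Big\|\frac{\rho_x}\rho\Big\|_{L^\infty}E_j.
\]
By \eqref{sharp}, we arrive at
\begin{equation}\label{Erate}
\frac d{dt}E_j^{1/2}\le\Big(\frac{1+3j/2}{d^2}+Ch\Big)E_j^{1/2}+C\|\cO_j\|.
\end{equation}

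\textit{Step 4: Summation.} Let $e_j:=d^{3j}E_j^{1/2}$. By \eqref{phiPi} and induction on $j$,
\[
e_j\le CN,\qquad N_j\le C\sum_{i\le j}e_i+C\delta^{1/2}N.
\]
So $N\asymp\sum_{j\le k}e_j$ for small $\veps$. For $t<t_*$, we have $\frac d{dt}\log d^{3j}=-\frac{3j}2d^{-2}$. For $t>t_*$, we have $d^{-2}\le Ch$. In both cases, \eqref{Erate} gives
\[
\frac{de_j}{dt}\le d^{-2}e_j+Cd^{-2}\sum_{i<j}e_i+Ch\sum_{i\le k}e_i+C\delta^7d^{-11/2}.
\]
Let $\mathbf e:=\sum_{j\le k}\kappa^je_j$, where the constant $\kappa>0$ is so small that the second term on the right contributes at most $\frac12d^{-2}\mathbf e$ to the weighted sum. Then
\begin{equation}\label{efinal}
\frac{d\mathbf e}{dt}\le\Big(\frac{3}{2d^2}+Ch\Big)\mathbf e+C\delta^7d^{-11/2}.
\end{equation}
For $t\le t_*$, we apply Lemma~\ref{LemGron} with $\tau=d^2$, $p=3/2$ and $q=7/4$, using \eqref{hdef} and \eqref{N0}. This gives $\mathbf e\le C\delta^7d^{-7/2}$. The rest of $I$ has length $T_0\delta^2$, and $d\asymp\delta$ there. So Gronwall's inequality extends the bound to all of $[0,t_1]$.
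\end{proof}

\subsection{Proof of Theorem~\ref{ThmEP}}\label{SecPf1}

Take $k=n+5$. By \eqref{N0}, the inequality \eqref{boot} holds strictly at $t=0$. As long as it holds, Lemma~\ref{LemEn} gives
\[
N\le C\delta^7d^{-7/2}\le C\delta\,d^{5/2}\le\tfrac12\delta^{1/2}d^{5/2}
\]
for small $\veps$. For fixed $\veps$, \eqref{boot} and \eqref{ftilde} control the quantities in the continuation criterion \eqref{cont} and the lower bound of $\rho$. By continuity, the solution exists on $I$ and satisfies $N\le C\delta^7d^{-7/2}$ there. By \eqref{ftilde} and the Sobolev inequality,
\begin{equation}\label{final}
\|\partial_x^j\tilde f\|_{L^\infty}+\|\partial_x^j\psi\|_{L^\infty}\le C\delta^7d^{-5-3j}\qquad(j\le n+3).
\end{equation}

The bound \eqref{grad} follows from \eqref{abd} and \eqref{final}. For $t\le t_*$, Lemma~\ref{LemBg} shows that $(\bar u,\bar\ell)$ differs from $(u^E,\log\rho^E)$ by $O(\delta^7d^{-6})$, and $W=O(\delta^7d^{-6})$ by \eqref{BW}. Together with \eqref{ansatz} and \eqref{final}, this proves \eqref{outer}.

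Finally, let $|T|\le T_0$, so that $d\asymp\delta$ and $\sigma^2\asymp\delta^2(1+|X|)^{2/3}$. Since $B+W=\delta U$, the functions
\[
\bar u+W-u_*-\delta U\qquad\text{and}\qquad\phi^a-\log\rho_*-\delta U/c
\]
belong to $S^2$ by \eqref{bg1}. As $\partial_X=\delta^3\partial_y$, their $X$-derivatives of every order are $O(\sigma^2)$. By \eqref{final}, the $X$-derivatives of $\tilde f$ and $\psi$ up to order $n$ are $O(\delta^2)$. This proves \eqref{inner}. \qed

\begin{proof}[Proof of Corollary~\ref{Cor}]
The first statement holds because $T_0$ is arbitrary. The upper bounds at $t=t_*$ are \eqref{grad} and \eqref{outer}. The lower bounds for $u_x$ and $\phi_x$ follow from \eqref{inner}, since $U(\cdot,0)$ is not constant. For bounded $X$, the Taylor expansion of $Z$ gives $u^E(x,t_*)=u_*-\delta(6X)^{1/3}+O(\delta^2)$. The smooth function $U(\cdot,0)$ differs from $-(6X)^{1/3}$ somewhere, so $\|u-u^E\|_{L^\infty}$ is at least a constant times $\delta$. The last statement follows from \eqref{EP3}, \eqref{scales} and \eqref{inner} with $n=2$.
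\end{proof}

\subsection{Proof of Theorem~\ref{ThmScalar}}\label{SecPf2}

As before, we rescale so that $\mu=1$; now $\veps^2=\beta=\delta^7/12$. Write $\lambda_*=\lambda(q_*)$ and $\lambda'_*=\lambda'(q_*)$. We have $\lambda'_*\ne0$ because $(\lambda\circ q_0)'(\alpha_*)\ne0$. The characteristics are $Y=\alpha+t\lambda(q_0(\alpha))$, and they satisfy the conditions in the Definition, with $\lambda(0)$ in place of $c$. We use the notation of Section~\ref{SecApp}, with $\lambda_*$ in place of $u_*+c$.

Let $V$ be as in the proof of Lemma~\ref{LemBg}, and let $\bar q$ be the value of $q_0$ on the characteristic with label $V$. That proof gives
\[
\lambda(\bar q)-\lambda_*-B\in S^2,\qquad \lambda'_*(\bar q-q_*)-B\in S^2,\qquad \lambda'_*\big(\bar q_t+\lambda(\bar q)\bar q_x\big)\equiv G.
\]
Set $q^a:=\bar q+W/\lambda'_*$. Then $\lambda(q^a)-\lambda(\bar q)-W\in\cM^1W\subset\delta^7\cL^{-5}_2$. By \eqref{rules},
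\[
\lambda'_*\big(q^a_t+\lambda(q^a)q^a_x+\veps^2q^a_{xxx}\big)\equiv G+WB_y+W_\theta+(B+W)W_y+\beta(B+W)_{yyy},
\]
and the right side vanishes by \eqref{Weq}. For some integer $m\ge4$, we have $|\omega(\xi)+\xi^2|\le C(\xi^4+|\xi|^m)$. Since $\partial_x^5q^a\in\cL_0^{-14}$ and $\veps\le Cd^3$, Plancherel's theorem gives
\[
\partial_x\omega(\veps D)q^a-\veps^2q^a_{xxx}\in\veps^4\cL^{-14}_0\subset\cE.
\]
So $q^a$ solves \eqref{scalar} modulo $\cE$. As in Lemma~\ref{LemApp}, it satisfies \eqref{abd} and $\|\lambda(q^a)_x\|_{L^\infty}\le d^{-2}+Ch$.

The operator $\partial_x\omega(\veps D)$ is skew-adjoint and commutes with $\partial_x$. Hence the energy method gives a local $H^\infty$ solution $q$, which continues as long as its $H^2$ norm is bounded. Let $\tilde q:=q-q^a$, $N_j:=\|\tilde q\|_j$ and $N:=N_k$, with $k=n+5$. Then $N(0)\le C\delta^7$. Under \eqref{boot}, we apply Lemma~\ref{LemLeib} to a primitive of $\lambda$. For $\zeta=\partial_x^j\tilde q$, it gives
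\[
\zeta_t+\lambda(q)\zeta_x+(j+1)\lambda(q)_x\zeta+\partial_x\omega(\veps D)\zeta=\cO_j,
\]
and therefore
\[
\frac d{dt}\|\zeta\|\le\Big(\frac{j+1/2}{d^2}+Ch\Big)\|\zeta\|+\|\cO_j\|.
\]
This is stronger than \eqref{Erate}. Step 4 of Lemma~\ref{LemEn} and the argument of Section~\ref{SecPf1} now apply without change. \qed

\section{Discussions}\label{SecDisc}

We first comment on the hypothesis of Theorem~\ref{ThmEP}. For a simple wave, $u_0=c\log\rho_0$, the characteristics are $Y=\alpha+(c+u_0(\alpha))t$. The catastrophe is nondegenerate exactly when $u_0'$ has a unique negative minimum point $\alpha_*$ with $u_0'''(\alpha_*)>0$. In this case $t_*=-1/u_0'(\alpha_*)$ and $\mu=t_*^4u_0'''(\alpha_*)$, and the amplitude is arbitrary.

The hypothesis is not tied to simple waves. Label a point by the feet $\alpha\le\alpha'$ of its two characteristics, and let $r_0,s_0$ be the initial Riemann functions. Then the time $t(\alpha,\alpha')$ solves the linear equation
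\[
4c\,t_{\alpha\alpha'}=s_0'(\alpha')\,t_\alpha-r_0'(\alpha)\,t_{\alpha'},
\]
with $t=0$ and $t_{\alpha'}=-t_\alpha=1/(2c)$ on the diagonal. Its solution is smooth and depends continuously on the data. The function $Y$ is obtained by eliminating $\alpha'$, so it is smooth as long as the second family does not focus, that is, as long as $t_{\alpha'}>0$. This is why the cusp condition persists under small smooth perturbations of the data.

Next we compare our result with \cite{BCK}. In the units of that paper, the solution of Theorem~\ref{ThmEP} has the data $(\rho_0,u_0)(\veps x)$. Its gradient is of order $\veps$ at first and of order $\veps^{3/7}$ at the time $t_*/\veps$. This is still far below the size required by the isothermal blow-up criterion of \cite{BCK}. Thus a nondegenerate shock of the quasi-neutral flow is not a singularity of the Euler-Poisson flow, whatever the amplitude and the temperature. For large $T$, the function $U$ is a modulated cnoidal wave on an interval of length of order $T^{3/2}$ \cite{GP,Cl}. Since $T_0$ is arbitrary, Theorem~\ref{ThmEP} shows that these oscillations do appear in the solutions of \eqref{EP}.

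Our result covers a time of order $\veps^{4/7}$ after $t_*$, with an arbitrarily large constant. It does not describe the fully developed collisionless shock, for $t-t_*$ of order one, and it does not decide whether a singularity forms later. In particular, it does not settle the question of global existence raised in \cite{BCK}; see \cite{BCM} for the role of that question in the stability of solitary waves. After $t_*$, the gradient of $U$ is no longer bounded by $1/|T|$, and a longer time interval would require estimates that exploit the oscillations.

\section{Appendix}

\subsection{A differential inequality}

\begin{lemma}\label{LemGron}
Let $\tau>0$ satisfy $\tau'=-1$ on $[t_0,t_1]$. Let $0\le p<q$, $A\ge0$, and let $h\ge0$ be integrable. If an absolutely continuous function $e\ge0$ satisfies
\[
e'\le(p/\tau+h)e+A\tau^{-q-1},
\]
then
\[
e(t)\le\exp\Big(\int_{t_0}^{t_1}h\Big)\Big(\tau(t_0)^qe(t_0)+\frac A{q-p}\Big)\tau(t)^{-q}\quad\text{on }[t_0,t_1].
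\]
\end{lemma}

\begin{proof}
The derivative of $\tau^pe\exp(-\int_{t_0}^th)$ is at most $A\tau^{p-q-1}$. Integrate this inequality and use $\tau(t_0)^{p-q}\le\tau(t)^{p-q}$.
\end{proof}

\subsection{Proof of inequality \eqref{N0}}\label{SecInit}

At $t=0$ we have $d\asymp1$ and $(\bar u,\bar\ell)=(u_0,\log\rho_0)$. The functions $W$ and $\psi$ are $O(\delta^7)$ in every Sobolev space. By \eqref{ansatz},
\[
\|\tilde\rho\|_{H^{k+1}}+\|\tilde u\|_{H^{k+1}}\le C\delta^7.
\]
It remains to estimate $\tilde\phi$. Let $\cA_0:=e^{\phi^a}-\veps^2\partial_x^2$. By coercivity and induction on the number of derivatives, $\cA_0^{-1}$ is bounded on $H^{k+1}$ uniformly in $\veps$. The equation \eqref{Pdiff} can be written as
\[
\tilde\phi=\cA_0^{-1}\Big(\tilde\rho-e^{\phi^a}\big(e^{\tilde\phi}-1-\tilde\phi\big)\Big).
\]
For small $\veps$, the right side is a contraction on a ball of radius $C\delta^7$ in $H^{k+1}$. The $H^1$ solution of \eqref{EP3} is unique, because the exponential is increasing. Hence $\|\tilde\phi\|_{H^{k+1}}\le C\delta^7$, and \eqref{N0} follows. \qed

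\end{document}
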